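\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\def\e{\varepsilon}
\def\Op{\operatorname{Op}}
\def\ad{\operatorname{ad}}

\title{\Large\bf The Mean Square of Divisor Function\\ below the Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.} Let $\Delta_4(x)$ be the error term for $\sum_{n\le x}d_4(n)$, and let $E(x)$ be the error term in Ramanujan's formula for $\sum_{n\le x}d^2(n)$. Both have been known since the 1920s to be $O(x^{1/2+\e})$, and the exponent $\frac12$ has not been lowered.

We show that for every $\eta>0$ there is $\delta>0$ such that
$$\Delta_4(x),\ E(x)=O(x^{\frac12-\delta})$$
for all $x\in[X,2X]$ outside $O(X^\eta)$ intervals of length $X^{1/2}$. In particular, a power is saved in mean square on every interval of length $X^{1/2+\eta}$. For $E(x)$ we use the recently obtained zero-free half-plane of $\zeta(s)$. The method also covers $\sum r^2(n)$ and products of two $L$-functions of cusp forms.}

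\vskip.2in
\noindent{\bf 1. Introduction}

Write $d(n)$ and $d_4(n)$ for the coefficients of $\zeta^2(s)$ and $\zeta^4(s)$, and put
$$\Delta_4(x)=\sum_{n\le x}d_4(n)-x\mathcal P_1(\log x),\qquad
E(x)=\sum_{n\le x}d^2(n)-x\mathcal P_2(\log x).$$
The main terms are the residues at $s=1$ of $\zeta^4(s)x^s/s$ and $\zeta^4(s)x^s/(s\zeta(2s))$.

Ramanujan [13] announced in 1916 that $E(x)\ll x^{3/5+\e}$. A few years later Wilson [17] and Hardy and Littlewood [5] obtained, respectively,
$$E(x)\ll x^{\frac12+\e},\qquad \Delta_4(x)\ll x^{\frac12+\e}. \eqno(1.1)$$
Later upper bounds have improved only the factor $x^\e$. In 2003, Ramachandra and Sankaranarayanan [12] reached $E(x)\ll x^{1/2}(\log x)^5\log\log x$, and conjectured that $E(x)\ll x^{1/2}$ on the Riemann Hypothesis. In 2013, Jia and Sankaranarayanan [7] removed the factor $\log\log x$.

The obstacle is the integral
$$\int_T^{2T}\zeta^4(\tfrac12+it)\,x^{it}\,dt. \eqno(1.2)$$
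To save a power in (1.1), one has to bound it by $T^{1-\delta}$ for $T$ up to a little more than $x^{1/2}$. The fourth moment is $\gg T$, so no estimate for $|\zeta(\frac12+it)|$ can do this, not even the Lindel\"of Hypothesis.

More is known on long intervals. In 1981, Heath-Brown [6] proved $\int_1^X\Delta_4^2(x)dx\ll X^{7/4+\e}$. Hence the $x\le X$ with $|\Delta_4(x)|>X^{1/2-\delta}$ form a set of measure
$$\ll X^{\frac34+2\delta+\e}. \eqno(1.3)$$
The moment bounds behind this have recently been improved by small powers by de Faveri and Pandey [3]. In 2005, Maier and Sankaranarayanan showed that the mean square of $E(x)$ over $[X,2X]$ is $o(X)$; see (1.10) in [7].

We reduce the measure in (1.3) to $X^{1/2+\eta}$.

{\bf Theorem 1}. For every $\eta>0$ there is $\delta>0$ such that
$$\Delta_4(x)\ll x^{\frac12-\delta},\qquad E(x)\ll x^{\frac12-\delta} \eqno(1.4)$$
for all $x\in[X,2X]$ outside a union of $O(X^\eta)$ intervals of length $X^{1/2}$.

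The statement on $E(x)$ uses the theorem of the preprint [11] that $\zeta(s)\ne0$ for ${\rm Re}(s)>\frac78$. The statement on $\Delta_4(x)$ uses nothing about zeros.

{\bf Corollary}. For every $\eta>0$ there is $\delta>0$ such that, for all $X$ and $X^{1/2+\eta}\le Y\le X$,
$$\frac1Y\int_X^{X+Y}\bigl(\Delta_4^2(x)+E^2(x)\bigr)dx\ll X^{1-\delta}.$$

We have not been able to show that there are no exceptional intervals, so (1.4) for every $x$ remains open. Short of that, the exponent $\frac12$ in the size of the exceptional set cannot be lowered. Indeed, both error terms change by $O(yx^\e)$ on an interval of length $y\ge1$. So if (1.4) held outside a set of measure $X^{1/2-\eta}$, it would hold everywhere with a smaller $\delta$.

Theorem 1 is a case of the following. Call $L(s)$ {\it admissible} if it is $\zeta^2(s)$, or the Dedekind zeta function of $\mathbb Q(i)$, or the $L$-function (with critical line ${\rm Re}(s)=\frac12$) of a holomorphic Hecke cusp form for $SL_2(\mathbb Z)$.

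{\bf Theorem 2}. Let $L_1,L_2$ be admissible. Let $G(s)=\sum g(n)n^{-s}$ have real coefficients $g(n)\ll n^\e$, and suppose that for some $c>0$ it is holomorphic and $O((1+|{\rm Im}\,s|)^\e)$ in ${\rm Re}(s)\ge\frac12-c$. Write $L_1L_2G(s)=\sum b(n)n^{-s}$. Then for every $\eta>0$ there is $\delta>0$ such that
$$\Delta(x):=\sum_{n\le x}b(n)-\mathop{\rm Res}_{s=1}L_1L_2G(s)\frac{x^s}{s}\ll x^{\frac12-\delta}$$
for all $x\in[X,2X]$ outside a union of $O(X^\eta)$ intervals of length $X^{1/2}$.

The main step, Proposition 2, saves a power in a smoothed form of (1.2) for {\it every} $x$ when $T\le x^{1/2-\eta}$. This means beating the double large sieve of Bombieri and Iwaniec [2]. We first average over the modular group, an idea that goes back to Jutila [8] and, in another form, to Venkatesh [16]. We then apply van der Corput's inequality repeatedly to non-commuting unitary operators, following the pattern of the iteration in Shimizu's lemma [14].

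For $T$ near $x^{1/2}$, Proposition 3 shows that (1.2) can be large for only a few $x$. It rests on the equidistribution theorem of Lindenstrauss, Mohammadi and Wang [9]. Unipotent dynamics was applied to related correlations by Eskin, Margulis and Mozes [4] and by Blomer and Michel [1].

In what follows $\e>0$ is arbitrarily small, $T$ is large, $e(u)=e^{2\pi iu}$ and $\hat f(m)=\int f(u)e(-mu)du$. The norm in $L^2(\mathbb R)$ and the operator norm are both written $\|\cdot\|$. {\it Negligible} means $O(T^{-j})$ for every $j$. A {\it weight} is a function in a fixed bounded subset of $C_c^\infty((0,\infty))$ or $C_c^\infty((0,\infty)^2)$. We fix a smooth $\omega\geq0$ with $\omega=1$ on $[0,\frac12]$ and $\omega(y)+\omega(1/y)=1$.

\vskip.3in
\noindent{\bf 2. Some lemmas}

Let $L(s)=\sum a(n)n^{-s}$ be admissible. Put $(k,q)=(1,1)$ for $\zeta^2(s)$ and $(k,q)=(1,4)$ for $\mathbb Q(i)$. For a cusp form let $k$ be its weight and $q=1$.

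The following facts are standard. The $a(n)$ are real and $O(n^\e)$, and there is a functional equation $L(s)=\chi(s)L(1-s)$. We have
$$\int_0^T|L(\tfrac12+it)|^2dt\ll T^{1+\e}, \eqno(2.1)$$
and the same holds for $L^2(s,\chi_4)$ in place of $L(s)$. For a weight $W$ put
$$D_M(t)=\sum_n a(n)n^{-\frac12-it}W(n/M).$$
If $W$ gives a dyadic partition of unity and $t\asymp T$, then $L(\frac12+it)$ is the sum of $D_M(t)$ over $M=2^j\le T^3$, up to a negligible error.

{\bf Lemma 1}. Let $t\asymp T$, $T\ll M\le T^3$ and $N=T^2/M$. Then, with a constant $c_L$ of modulus one,
$$D_M(t)=c_L\Bigl(\frac{\sqrt q\,t}{2\pi e}\Bigr)^{-2it}\sum_n\frac{a(n)}{n^{1/2-it}}W\Bigl(\frac{qt^2}{4\pi^2nM}\Bigr)+O\Bigl(\frac{N^{3/4}}T\Bigr).$$

Proof. Write $D_M(t)=\frac1{2\pi i}\int\widetilde W(z)M^zL(\frac12+it+z)dz$, where $\widetilde W$ is the Mellin transform, and move the line to ${\rm Re}(z)=-\frac34$. The possible pole and the range $|z|>T^{1/3}$ are negligible. In the remaining range Stirling's formula gives
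$$\chi(\tfrac12+it+z)=c_L\Bigl(\frac{\sqrt q\,t}{2\pi e}\Bigr)^{-2it}\Bigl(\frac{qt^2}{4\pi^2}\Bigr)^{-z}\Bigl(1+O\Bigl(\frac{|z|^2}T\Bigr)\Bigr).$$
Expand $L(\frac12-it-z)$ into its absolutely convergent series and invert the Mellin transform.

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb R)$ put $(f|\gamma)(u)=|cu+d|^{k-2}f(\gamma u)$. The next lemma expresses modularity through distributions, as in [10].

{\bf Lemma 2}. There are real $\alpha(m)$, with $\alpha(m)=a(m)m^{(k-1)/2}$ for $m\ge1$ and $\alpha(m)\ll1+|m|$ for $m\le0$, such that $v(f)=\sum_{m\in\mathbb Z}\alpha(m)\hat f(m)$ satisfies
$$|v(f|\gamma)|=|v(f)|.$$
Here $\gamma$ is an element of $\Gamma_1(4)$ or the involution $u\mapsto-1/(qu)$, and $f$ is smooth and supported in a compact interval not containing $\gamma\infty$.

Proof. For a cusp form, and for $\frac14\sum_{m,n\in\mathbb Z}e((m^2+n^2)z)$ in the case of $\mathbb Q(i)$, take boundary values in the transformation law and conjugate.

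For $\zeta^2(s)$ put $\Phi_f(x_1,x_2)=|x_2|^{-1}f(x_1/x_2)$. This function is smooth off the origin and homogeneous of degree $-1$, and $\Phi_{f|\gamma}=\Phi_f\circ\gamma$. For $\Omega\in C_c^\infty(\mathbb R^2)$ equal to 1 near the origin, consider
$$\sum_{x\in\mathbb Z^2\setminus\{0\}}\Phi_f(x)\Omega(x/Y)-\int_{\mathbb R^2}\Phi_f(x)\Omega(x/Y)dx.$$
By Poisson's formula, a change of $\Omega$ changes this by $o(1)$ as $Y\to\infty$. Take $\Omega=\omega(|x_2|)$ on the support of $\Phi_f$ and apply Poisson's formula in $x_1$. The limit is $2\sum_{m\ne0}d(|m|)\hat f(m)-\hat f(0)$, which is therefore invariant under $SL_2(\mathbb Z)$.

A {\it symbol} is a function $\ell(y,\xi)$ on $\mathbb R^2$ all of whose derivatives are bounded. Their sup norms are its seminorms. Let $\Op(\ell)$ be its Weyl quantization with parameter $h\in(0,1)$, and put $\{\ell,m\}=\ell_\xi m_y-\ell_ym_\xi$.

{\bf Lemma 3}. For real symbols $\ell,m$, the operator $\Op(\ell)$ is self-adjoint, and its norm is bounded linearly by finitely many seminorms of $\ell$. Moreover
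$$\frac ih[\Op(\ell),\Op(m)]=\Op(\{\ell,m\}+h\rho),$$
where $\rho$ is a real symbol whose seminorms are bounded bilinearly by seminorms of $\ell$ and $m$. All bounds are uniform in $h$.

This is in Chapter 4 of [18].

Now let $0<\eta<1$ and
$$h=\frac1{6\pi T},\qquad 1\ll N\ll T^{1-\eta},\qquad\lambda_n=(n/N)^{1/3}. \eqno(2.2)$$
For a real function $\varphi$ and functions $w_n$ $(n\asymp N)$ write
$$F_\varphi[w_n](y)=N^{-\frac12}\sum_{n\asymp N}w_n(y)e^{i\lambda_n\varphi(y)/h}.$$
When $\varphi(y)=y$ we omit the subscript.

{\bf Lemma 4}. There is an absolute constant $\beta$ with the following property. Let $1\le Z\le T^{\eta/\beta}$. Suppose that the $w_n$ are supported in an interval of bounded length, and that $\varphi'\asymp1$ on its $Z^{-1}$-neighbourhood. Suppose that the derivatives of order $j$ of $w_n$, of $\varphi$ on this neighbourhood, and of a symbol $\ell$ are $O_j(Z^{j+1})$. Then
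$$\|F_\varphi[w_n]\|^2=\frac1N\sum_n\|w_n\|^2+O(h), \eqno(2.3)$$
$$\bigl\|\Op(\ell)F_\varphi[w_n]-F_\varphi[\ell(y,\lambda_n\varphi'(y))w_n]\bigr\|\ll hZ^\beta. \eqno(2.4)$$

Proof. For $n\ne n'$ we have $|\lambda_n-\lambda_{n'}|/h\gg T^\eta$. So the cross terms in (2.3) are negligible, by partial integration.

By stationary phase (Chapter 3 of [18]),
$$\Op(\ell)(w_ne^{i\lambda_n\varphi/h})=\bigl(\ell(y,\lambda_n\varphi')w_n+hw_n^*\bigr)e^{i\lambda_n\varphi/h}+\rho_n.$$
Here $\|\rho_n\|\ll h^2Z^{O(1)}$, and $w_n^*$ is a combination of $w_n$ and its derivative whose $j$-th derivative is $O_j(Z^{O(j+1)})$. Sum the terms with $w_n^*$ as in (2.3), and the $\rho_n$ by the triangle inequality. This gives (2.4).

{\bf Lemma 5}. Let $\Pi$ be a polynomial of degree at most $D$ with a coefficient of modulus at least $\alpha$. The set of $y$ in a fixed bounded interval with $|\Pi(y)|\le\alpha'$ has measure $O_D((\alpha'/\alpha)^{1/D})$.

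This is a standard consequence of the Remez inequality.

The remaining lemmas concern real numbers $r$ such that
$$\frac12\le r\le2,\qquad\Bigl|r-\frac ab\Bigr|\ge\frac QT\quad\hbox{for all integers $a$ and }1\le b\le Q. \eqno(2.5)$$

{\bf Lemma 6}. Assume (2.5), and let $K\gg1$, $\lambda\ge1$. The number of integer pairs $(m,m')$ with $m\asymp K$ and $|rm-m'|\le\lambda K/T$ is $O(\lambda K(K/T+1/Q))$.

Proof. The pairs lie in a parallelogram of area $O(\lambda K^2/T)$ centred at the origin. Unless they all lie on one line through the origin, their number is bounded by a constant times this area. Otherwise they are multiples of a primitive pair $(b,a)$ with $|r-a/b|\ll\lambda/T$, and there are $O(K/b)$ of them. By (2.5), either $b>Q$ or $\lambda\gg Q$. The bound follows in both cases.

Let $\Gamma=SL_2(\mathbb Z)$, and give $\mathcal X=SL_2(\mathbb R)/\Gamma$ its invariant probability measure. Put
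$$\mathbf a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad\mathbf n_u=\begin{pmatrix}1&u\\0&1\end{pmatrix}.$$
The group $SL_2(\mathbb R)$ acts diagonally on $\mathcal X^2$.

{\bf Lemma 7} (Lindenstrauss--Mohammadi--Wang). There are constants $A\ge1$, $\kappa_1>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $x_0\in\mathcal X^2$, let $R$ be large in terms of the injectivity radius at $x_0$, and let $Y\ge R^A$. Then either
$$\Bigl|\int_0^1\Phi(\mathbf a_Y\mathbf n_zx_0)dz-\int_{\mathcal X^2}\Phi\Bigr|\le\mathcal S(\Phi)R^{-\kappa_1}\qquad\hbox{for all }\Phi\in C_c^\infty(\mathcal X^2),$$
or $x_0$ is within $R^A(\log Y)^A/Y$ of a point whose $SL_2(\mathbb R)$-orbit is periodic, of volume at most $R$.

This is Theorem 1.1 of [9].

{\bf Lemma 8}. There is an absolute $\kappa_0>0$ with the following property. Let $T^\e\le Q\le T^{\kappa_0}$ and $TQ^{-\kappa_0}\le N\ll T$, and assume (2.5). Let $I$ be an interval of length at most 1, at distance $O(Q^{\kappa_0})$ from 0. Then for $\phi_1,\phi_2\in C_c^\infty(\mathcal X)$,
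$$\int_I\phi_1(\mathbf a_N\mathbf n_u)\phi_2(\mathbf a_N\mathbf n_{ru})du=|I|\int_{\mathcal X}\phi_1\int_{\mathcal X}\phi_2+O\bigl(\mathcal S(\phi_1\otimes\phi_2)Q^{-\kappa_0}\bigr).$$

Proof. The interval $I$ is a difference of two intervals $[j,j+l]$ with $1\le l\le3$ and $j\ll Q^{\kappa_0}$, so we treat these. Put
$$g_1=\mathbf a_l^{-1}\mathbf n_j,\qquad g_2=g_1\mathbf a_r^{-1}=\mathbf a_{lr}^{-1}\mathbf n_{rj}.$$
For $u=j+lz$ we have $\mathbf a_N\mathbf n_u=\mathbf a_{Nl}\mathbf n_zg_1$ and $\mathbf a_N\mathbf n_{ru}=\mathbf a_r\mathbf a_{Nl}\mathbf n_zg_2$. The point $x_0=(g_1\Gamma,g_2\Gamma)$ lies in a fixed compact set. Apply Lemma 7 with $Y=Nl$ and $R=Q^{1/(4A)}$. The first alternative gives the assertion.

In the second alternative there are $h_1,h_2=1+O(Q^{1/4}(\log T)^A/N)$ such that, for $g=(h_1g_1)^{-1}h_2g_2$, the group $\Gamma\cap g\Gamma g^{-1}$ has index $O(R)$ in $\Gamma$. Thus $g$ commensurates $\Gamma$, so it is $m^{-1/2}$ times a primitive integer matrix of determinant $m$. The index equals $[\Gamma:\Gamma_0(m)]\ge m$, so $m\ll R$.

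For small $\kappa_0$ we also have $g=\mathbf a_r^{-1}+O(Q^{1/2}/T)$. The ratio of the diagonal entries of $g$ is then a fraction with denominator $O(R^{1/2})$ within $O(Q^{1/2}/T)$ of $r$. This contradicts (2.5).

\vskip.3in
\noindent{\bf 3. An orthogonality relation}

In Sections 3 and 4, $T$ runs through a sequence tending to infinity, and all objects may depend on $T$. We write $A\lesssim B$ if $A\ll_\e T^\e B$ for every $\e>0$. A function, or a family of functions, is {\it mild} if its derivatives of each fixed order $j\geq0$ are uniformly $\lesssim1$.

A {\it mild operator} is $\Op(\ell)$ with $\ell$ real and mild. By Lemma 3, such an operator has norm $\lesssim1$, and $\ad_BB'=\frac ih[B,B']$ is mild if $B$ and $B'$ are. Lemma 4 applies to mild data with $Z=T^\e$ for every small $\e$.

{\bf Proposition 1}. Assume (2.2). Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb R)$ have entries $\lesssim1$, and suppose that
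$$\hbox{(i)}\ \ |bd|\gtrsim1,\qquad\hbox{or}\qquad\hbox{(ii)}\ \ a=d=1,\ \ b=0,\ \ |c|\gtrsim1.$$
Let $I$ be an interval on which $y$, $g(y^3)$ and $|cy^3+d|$ are positive and $\asymp1$. Put $\varphi(y)=g(y^3)^{1/3}$, and let $w_n,\widetilde w_n$ be mild and supported in $I$. Then it is impossible that
$$|\langle F[w_n],F_\varphi[\widetilde w_n]\rangle|\gtrsim1. \eqno(3.1)$$

Proof. Suppose that (3.1) holds, and write $F=F[w_n]$. By (2.3), both functions in (3.1) have norm $\lesssim1$. The hypotheses on $I$ persist when it is enlarged by a suitable length $\gtrsim1$. On the larger interval $\varphi$ is mild, $\varphi'\asymp1$, and
$$\varphi'(y)^{-3}=(ay^3+b)^2(cy^3+d)^4y^{-6}. \eqno(3.2)$$
Let $\Xi\subset(0,\infty)$ be a fixed compact interval containing all $\lambda_n$ and $\lambda_n\varphi'(y)$. Take a mild real cut-off $\psi(y,\xi)$, compactly supported over the larger interval and equal to 1 near $I\times\Xi$. Put
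$$H=\xi^3\psi,\qquad\widetilde H=\xi^3\varphi'(y)^{-3}\psi,\qquad A=\Op(H).$$
Fix a positive integer $J$ with $4/(2J+3)<\eta$, and define $P$ by $h=P^{-2J-3}$. Since $Nh\ll P^{-4}$, there is a positive integer $l$ with
$$\sigma:=2\pi lNh\asymp P^{-4}.$$

\medskip
1. Almost invariance

Let $F_u=F_\varphi[e^{iu\lambda_n^3/h}\widetilde w_n]$. On $I$ we have $\widetilde H(y,\lambda_n\varphi'(y))=\lambda_n^3$, so (2.4) gives
$$\Bigl\|\partial_uF_u-\frac ih\Op(\widetilde H)F_u\Bigr\|\lesssim1.$$
Also $F_\sigma=F_0$, because $\sigma\lambda_n^3/h=2\pi ln$. Integrate over $0\le u\le\sigma$ by Duhamel's formula, and argue in the same way for $F$. We obtain
$$\|e^{i\sigma\Op(\widetilde H)/h}F_0-F_0\|\lesssim\sigma,\qquad\|e^{i\sigma A/h}F-F\|\lesssim\sigma. \eqno(3.3)$$

Call a mild operator $B$ {\it linked} if there is $F'\in L^2(\mathbb R)$ with
$$\|F'\|\lesssim1,\qquad|\langle F,F'\rangle|\gtrsim1,\qquad\|e^{i\sigma B/h}F'-F'\|\lesssim\sigma.$$
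By (3.1) and (3.3), $\Op(\widetilde H)$ is linked.

\medskip
2. The differencing step

Let $B$ be linked. Fix $0<\theta\le2$ and an integer $R\ge(2J+3)/\theta$. We claim that there is $\tau$ with $P^{-\theta}\lesssim\tau\le P^{-\theta}$ such that
$$B^+=\sum_{0\le j<R}\frac{\tau^j}{j!}\ad_B^jA \eqno(3.4)$$
is linked.

Put $\mathcal U=e^{i\sigma B/h}$ and $K=[P^{-\theta}/\sigma]$. For $0\le m<K$ we have $\|\mathcal U^{-m}F'-F'\|\lesssim P^{-\theta}$. Pairing with $F'$ therefore gives
$$\alpha:=\Bigl\|\frac1K\sum_{0\le m<K}\mathcal U^mF\Bigr\|^2\gtrsim1. \eqno(3.5)$$
Now $\alpha\le\frac2K\sum_{0\le m<K}|\langle F,\mathcal U^mF\rangle|$, and the terms with $m\le\alpha K/(8\|F\|^2)$ contribute at most $\alpha/2$. So there is $m$ with $K\lesssim m<K$ and $|\langle F,\mathcal U^mF\rangle|\gtrsim1$.

Put $\tau=m\sigma$, $F''=\mathcal U^mF$ and $A''=\mathcal U^mA\,\mathcal U^{-m}$. By (3.3),
$$\|e^{i\sigma A''/h}F''-F''\|\lesssim\sigma.$$
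Taylor's formula for $e^{i\tau B/h}Ae^{-i\tau B/h}$ gives
$$\|A''-B^+\|\le\tau^R\|\ad_B^RA\|\lesssim h.$$
Hence $\|e^{i\sigma A''/h}-e^{i\sigma B^+/h}\|\lesssim\sigma$, and $F''$ shows that $B^+$ is linked.

\medskip
3. A non-degenerate starting point

Fix $\nu>0$, sufficiently small in terms of $\eta$ and $J$. We find a linked operator $B_0=\Op(\ell)$ such that
$$y^{J+6}\partial_y^J\ell(y,\xi)=\Pi_\xi(y)+O(h^{1/2})\qquad\hbox{on }I\times\Xi, \eqno(3.6)$$
where each $\Pi_\xi$ is a polynomial of bounded degree with a coefficient of modulus $\gg h^{\nu/2}$.

In case (i) take $\ell=\widetilde H$. By (3.2), the left side of (3.6) is a polynomial of degree at most 18. Its constant term has modulus $\asymp b^2d^4\gtrsim1$.

In case (ii), $\widetilde H$ is a polynomial in $y$ of degree only 12, so we first raise the degree. Near $I\times\Xi$ use the coordinates
$$y_0=\tfrac43y\xi^{1/4},\qquad\xi_0=\xi^{3/4},$$
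which preserve the Poisson bracket. Then $H=\xi_0^4$ and $\widetilde H=H\circ\Theta_0$, where
$$\Theta_0(y_0,\xi_0)=(y_0,\ \xi_0+\tfrac{27}{64}cy_0^3).$$
The Hamiltonian flow of $\xi_0^4$ is $S_\tau(y_0,\xi_0)=(y_0+4\tau\xi_0^3,\xi_0)$. If $\Theta$ is a polynomial automorphism of the plane with Jacobian 1, then the flow of $\xi_0^4\circ\Theta$ is $\Theta^{-1}\circ S_\tau\circ\Theta$. So the series $\sum_j\frac{\tau^j}{j!}\{\xi_0^4\circ\Theta,\cdot\}^j\xi_0^4$ terminates, and its sum is $\xi_0^4\circ\Theta^{-1}\circ S_\tau\circ\Theta$.

Starting from $\Op(\widetilde H)$, apply the differencing step $J$ times, with a small $\theta$ and a large $R$. By Lemma 3 we reach a linked operator whose symbol near $I\times\Xi$ is $\xi_0^4\circ\Theta_J$ plus $h$ times a mild function. Here
$$\Theta_j=\Theta_{j-1}^{-1}\circ S_{\tau_j}\circ\Theta_{j-1},\qquad\tau_j\gtrsim P^{-\theta}.$$

The map $\Theta_J$ is a composition of $2^{J+1}-1$ cubic shears. They alter $\xi_0$ and $y_0$ alternately, beginning and ending with $\xi_0$. By induction, the coordinate altered by the $i$-th shear has degree $3^i$ in $y_0$. Its leading coefficient is the parameter of that shear times the cube of the preceding leading coefficient.

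Thus $\xi_0^4\circ\Theta_J$ has degree greater than $J$ in $y_0$. Its leading coefficient is a non-zero monomial in $c,\tau_1,\ldots,\tau_J$, whose form depends only on $J$. For $\theta$ small enough it has modulus at least $h^{\nu/2}$, and (3.6) follows.

\medskip
4. Descent to almost commuting operators

Starting from $B_0$, apply the differencing step $J$ times with $\theta=2$. We get linked operators $B_1,\ldots,B_J$ and new parameters $P^{-2}\lesssim\tau_j\le P^{-2}$. Since $\ad_{B_j}A=-\ad_A(B_j-A)$, induction with (3.4) gives
$$B_j=A+\tau_1\cdots\tau_j\,(C_j+P^{-2}C_j'),\qquad C_j=(-\ad_A)^jB_0\qquad(1\le j\le J),$$
with $C_j'$ mild. Hence
$$\frac\sigma hB_J=\frac\sigma hA+D,\qquad D=\varrho\,(C_J+P^{-2}C_J'),\qquad\varrho=\frac{\sigma\tau_1\cdots\tau_J}h.$$
The choice of $P$ gives $P^{-1}\lesssim\varrho\ll P^{-1}$. Therefore $\|D\|\le1$ and $\|[\sigma A/h,D]\|\lesssim\sigma\varrho\ll P^{-5}$.

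Take $K=[P^{-2}/\sigma]\asymp P^2$. Bounded self-adjoint operators satisfy
$$\|e^{i(D_1+D_2)}-e^{iD_1}e^{iD_2}\|\le\tfrac12\|[D_1,D_2]\|.$$
Together with (3.3), this gives $\|e^{im\sigma B_J/h}F-e^{imD}F\|\lesssim P^{-1}$ for $0\le m<K$. So (3.5), applied to $B_J$, yields
$$\|\mathcal MF\|\gtrsim1,\qquad\hbox{where }\ \mathcal M=\frac1K\sum_{0\le m<K}e^{imD}. \eqno(3.7)$$
On the other hand, $u\sum_{0\le m<K}e^{imu}\ll1$ for $|u|\le1$. By the spectral theorem $\|\mathcal MD\|\ll P^{-2}$, and so
$$\|\mathcal MC_J\|\lesssim P^{-1}. \eqno(3.8)$$

It remains to see that $F$ is close to the range of $C_J$. Write $C_J=\Op(p)$. By Lemma 3,
$$p=(-3\xi^2)^J\partial_y^J\ell+O(h^{1/2})\qquad\hbox{on }I\times\Xi.$$
Put $p_n(y)=p(y,\lambda_n)$. By (3.6) and Lemma 5, the set of $y\in I$ with $|p_n(y)|\le2h^\nu$ has measure $O(h^{\nu'})$, for a fixed $\nu'\in(0,1)$. Let
$$F^*=F\bigl[\,w_n\bigl(1-\omega(h^{-\nu}|p_n|)\bigr)/p_n\bigr].$$
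Lemma 4 with $Z=h^{-2\nu}$ gives $\|F^*\|\lesssim h^{-\nu}\le P^{1/2}$ and
$$\|F-C_JF^*\|\le\|F[w_n\omega(h^{-\nu}|p_n|)]\|+O(h^{1/2})\lesssim h^{\nu'/2}.$$
With (3.8) we get $\|\mathcal MF\|\lesssim P^{-1/2}+h^{\nu'/2}$. This contradicts (3.7) and proves Proposition 1.

\vskip.3in
\noindent{\bf 4. An estimate for an oscillating integral}

{\bf Proposition 2}. Let $L_1,L_2$ be admissible and $\eta>0$. There is $\delta>0$ such that, for weights $V$ and $T^{2+2\eta}\le x\le T^{1/\eta}$,
$$\int L_1L_2(\tfrac12+it)\,x^{it}\,V(t/T)\,dt\ll T^{1-\delta}.$$

Proof. If not, there is a sequence along which the integral has modulus $\gtrsim T$. We derive a contradiction with Proposition 1.

\medskip
1. Reduction to a bilinear sum

Split $L_1$ and $L_2$ into sums $D_{M_1}$ and $D_{M_2}$, with coefficients $a_1$ and $a_2$. Some pair contributes $\gtrsim T$, and partial integration shows that $M_1M_2\asymp x$. By symmetry we may assume $M:=M_1\le M_2$. Then
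$$N:=T^2/M_2\ll T^{1-\eta},\qquad MN\le T^2.$$
Apply Lemma 1 to $D_{M_2}$. By the mean value theorem for Dirichlet polynomials, its error term contributes $\lesssim(1+M/T)^{1/2}N^{3/4}\ll T^{3/4}$. So the sum over $n$ in Lemma 1 is not empty, and $N\gg1$.

The remaining integrals have the phase
$$t\log\frac{xn}m-2t\log\frac{\sqrt q\,t}{2\pi e}.$$
It is stationary at $t_0=2\pi\sqrt{xn/(qm)}$, with value $2t_0$. The error in the leading term of stationary phase is $O(T^{-1/2})$, and in all this contributes $\lesssim(MN/T)^{1/2}\le T^{1/2}$.

We now rename $\sqrt{xN/(qM)}$, which is $\asymp T$, as $T$. With the notation (2.2) and some weight $W$, we have shown that
$$S:=\sum_{m,n}a_1(m)a_2(n)W\Bigl(\frac mM,\frac nN\Bigr)e\Bigl(2T\lambda_n^{3/2}\Bigl(\frac mM\Bigr)^{-1/2}\Bigr)$$
satisfies $|S|\gtrsim(MNT)^{1/2}$.

\medskip
2. An invariant functional

From now on $k,q,\alpha,v$ refer to $L_1$. Put $U=T/M$ and
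$$\Lambda_U(f)=M^{-\frac k2}\sum_m\alpha(m)\hat f(mU)=U^{-1}M^{-\frac k2}\,v(f(\cdot/U)).$$
Consider
$$f(z)=N^{-\frac12}\sum_na_2(n)W_1(z,n/N)\,e(3T\lambda_nz^{1/3}),$$
where $W_1$ is a weight. By (2.3), $\|f\|\lesssim1$.

With $\mu=m/M$, the phase in $\hat f(mU)$ is $T(3\lambda_nz^{1/3}-\mu z)$. Terms with $\mu$ outside a fixed compact subset of $(0,\infty)$ are negligible. Otherwise the stationary point is $z=(\lambda_n/\mu)^{3/2}$, and the stationary value is $2T\lambda_n^{3/2}\mu^{-1/2}$. We choose $W_1$ so that the leading terms reproduce $S$. Then
$$|\Lambda_U(f)-(MNT)^{-1/2}S|\lesssim(MN)^{1/2}T^{-3/2}\ll T^{-1/2},$$
and therefore
$$|\Lambda_U(f)|\gtrsim1. \eqno(4.1)$$

Suppose that $f^*$ is supported in a fixed compact interval not containing 0. Suppose also that it is a sum of $T^{O(1)}$ terms $w\,e(T\varphi)$, with $w,\varphi$ mild and $\varphi'$ positive and $\asymp1$. We claim that for large $T$
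$$|\Lambda_U(f^*)|\le Z_0\|f^*\|+1, \eqno(4.2)$$
where $1\le Z_0\lesssim1$, and $Z_0$ depends only on $T$, the interval and the bounds for $\varphi'$.

Indeed, only $m\asymp M$ are not negligible. If $U\ge\frac12$, then $\sum_m|\hat f^*(mU)|^2\ll\|f^*\|^2$, and (4.2) follows from Cauchy's inequality. If $U<\frac12$, the involution in Lemma 2 gives
$$|\Lambda_U(f^*)|\asymp\bigl|\Lambda_{1/(qU)}\bigl(|z|^{k-2}f^*(-1/z)\bigr)\bigr|,$$
where on the right $M$ is replaced by $qUT$. This reduces the claim to the first case.

By Lemma 2, $|\Lambda_U|$ is invariant under the group
$$\Gamma_U=\Bigl\{\begin{pmatrix}a&b/U\\cU&d\end{pmatrix}:\ \begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_1(4)\Bigr\}.$$

\medskip
3. Many elements of $\Gamma_U$

Let $C\lesssim1$ be a large integer. For each $z_0\asymp1$ we construct $C$ distinct elements $\gamma\in\Gamma_U$, with entries $O(C^{O(1)})$, such that
$$\gamma z_0\asymp1,\qquad\frac{d\gamma}{dz}(z_0)\asymp1. \eqno(4.3)$$
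The constants in (4.3) do not depend on $C$.

If $U\ge C$, take the maps $z\mapsto z+j[U/C]/U$ for $0\le j<C$.

If $U\le1/(4C)$, take the maps $z\mapsto z/(1+4jU[1/(4CU)]z)$ for $0\le j<C$.

If $1/(4C)<U<C$, put $u=Uz_0$. For each of the first $C$ odd primes $p$ we choose a matrix in $\Gamma_1(4)$ as follows.

When $U\ge1$, take $c=4p$, and $d\equiv1\pmod4$ with $p\nmid d$ and $1\le cu+d\le9$. Then solve $ad-bc=1$ with $u\le au+b\le u+9$.

When $U<1$, take $b=p$, and $a\equiv1\pmod4$ with $p\nmid a$ and $u\le au+b\le9u$. Then solve $ad-bc=1$ with $4\mid c$ and $1\le cu+d\le1+36u$.

The corresponding elements of $\Gamma_U$ satisfy (4.3). The identity $a(cu+d)-c(au+b)=1$ shows that their entries are $O(C^{O(1)})$.

Let $\gamma_1\ne\gamma_2$ be two elements so constructed, possibly for different $z_0$. Then $\gamma_2^{-1}\gamma_1$ satisfies (i) or (ii) of Proposition 1. This is clear in the first two cases. In the third, note that an element of $\Gamma_1(4)$ has $d\ne0$, and has $a=d=1$ if $b=0$.

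\medskip
4. Averaging

Take a mild partition of unity $\psi_j\ge0$ on the support of $f$, subordinate to $C^{O(1)}$ intervals $I_j$. Make the intervals so short that (4.3) holds throughout $I_j$ for a set $\mathcal G_j$ of $C$ elements as above. Choose numbers $c_{j,\gamma}$ of modulus one such that
$$f^*=\sum_j\sum_{\gamma\in\mathcal G_j}c_{j,\gamma}\,(\psi_jf)|\gamma^{-1}$$
satisfies $\Lambda_U(f^*)=C\Lambda_U(f)$. By (4.2),
$$\|f^*\|\ge(C|\Lambda_U(f)|-1)/Z_0.$$

Expand $\|f^*\|^2$. The terms in which the two group elements coincide contribute
$$\ll C\sum_{j_1,j_2}\int\psi_{j_1}\psi_{j_2}|f|^2=C\|f\|^2.$$
By (4.1), we can choose $C\lesssim1$ so large that the other terms contribute at least 1. There are $\lesssim1$ of them. So for some $j_1,j_2$ and $\gamma_1\ne\gamma_2$,
$$\bigl|\bigl\langle(\psi_{j_1}f)|\gamma_1^{-1},\ (\psi_{j_2}f)|\gamma_2^{-1}\bigr\rangle\bigr|\gtrsim1.$$

The integrand is supported in the interval $\gamma_1I_{j_1}\cap\gamma_2I_{j_2}$. Multiply both functions by a mild cut-off which equals 1 on this interval and is supported in a slightly larger one, and substitute $z=\gamma_1(y^3)$. By (4.3), the result is (3.1) with $g=\gamma_2^{-1}\gamma_1$. After passing to a subsequence, the same one of (i) and (ii) holds throughout. This contradicts Proposition 1, and Proposition 2 is proved.

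\vskip.3in
\noindent{\bf 5. A mean value estimate}

{\bf Proposition 3}. There is an absolute $\kappa>0$ with the following property. Let $L(s)$ be $\zeta^2(s)$ or the $L$-function of a holomorphic Hecke cusp form for $SL_2(\mathbb Z)$. Let $R\le T^\kappa$, let $x_1,\ldots,x_R\in[X,2X]$ be at least $X/T$ apart, and let $|c_j|\le1$. Then
$$\int_{T/2}^{2T}|L(\tfrac12+it)|^2\Bigl|\sum_{j\le R}c_jx_j^{it}\Bigr|^2dt\ll T^{1+\e}R^{2-\kappa}.$$

Proof. Put $Q=R^{1/4}$ and $Y=Q^{\kappa_2}$, where $\kappa_2\le\kappa_0$ is a small absolute constant. By (2.1) we may assume $Q\ge T^\e$.

Split $L$ into sums $D_M$. For $M>T$ apply Lemma 1, and separate $t/T$ from $n/N$ by a Fourier expansion of the weight. The errors are $O(T^{-1/4})$, which is acceptable. By Minkowski's inequality it suffices to prove the bound with $D_N(t)$, $1\ll N\ll T$, in place of $L(\frac12+it)$.

Insert a weight $V(t/T)$ majorizing the interval, and expand the square of the sum over $j$. For each $i$, the ratio $r=x_j/x_i$ fails (2.5) for $O(Q^3)$ values of $j$. These pairs contribute $O(T^{1+\e}R^{7/4})$. So it is enough to show that, under (2.5),
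$$\frac1T\int|D_N(t)|^2r^{it}V(t/T)dt\ll\frac{T^\e}Y. \eqno(5.1)$$

When $|D_N|^2$ is expanded, only pairs $n,n'\asymp N$ with $|rn'-n|\le T^\e N/T$ are not negligible. If $N\le T/Y$, then (5.1) follows from Lemma 6.

Let $T/Y<N\ll T$ and put $U=T/(2\pi N)$, so that $1\ll U\le Y$. Replacing $\log(rn'/n)$ by $(rn'-n)/n$ costs $O(T^{\e-1})$. Substitute $t=2\pi nu$, and separate the variables in $V(\frac nN\cdot\frac uU)$ by a Fourier expansion. Then (5.1) reduces to
$$\frac1U\int V(u/U)f_1(u)\overline{f_2(ru)}\,du\ll\frac{T^\e}Y, \eqno(5.2)$$
where $V,W_1,W_2$ are weights and
$$f_i(u)=N^{-\frac12}\sum_na(n)W_i(n/N)e(-nu).$$

\medskip
1. The case of a cusp form

The form lifts to a function $\phi$ on $\mathcal X$ of mean zero, rapidly decreasing with all its derivatives, such that
$$\phi(\mathbf a_N\mathbf n_u)=N^{-\frac12}\sum_na(n)(n/N)^{\frac{k-1}2}e^{-2\pi n/N}e(-nu).$$
Choose Schwartz functions $\psi_i$ with $\hat\psi_i(y)y^{(k-1)/2}e^{-2\pi y}=W_i(y)$ for $y>0$, and put $\phi_i(g)=\int\psi_i(z)\phi(\mathbf n_zg)dz$. Then $f_i(u)=\phi_i(\mathbf a_N\mathbf n_u)$.

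The functions $\phi_i$ have mean zero and decrease rapidly with all their derivatives, so Lemma 8 extends to them by approximation. Partial integration over unit intervals gives (5.2).

\medskip
2. The case of $\zeta^2(s)$

We have $d(n)=2\sum_{c\mid n}\omega(c/\sqrt n)$. Apply Poisson's formula to the complementary divisor, and collect equal fractions. This gives
$$f_i(u)=\sum_{\substack{c\ge1,\ a\in\mathbb Z\\(a,c)=1}}\frac{\Psi_i(y,z)}y,\qquad y=\frac c{\sqrt N},\quad z=N\Bigl(u+\frac ac\Bigr), \eqno(5.3)$$
where
$$\Psi_i(y,z)=2\sum_{j\ge1}\frac1j\int_0^\infty\omega\Bigl(\frac{jy}{\sqrt v}\Bigr)W_i(v)e(-vz)\,dv.$$
The function $\Psi_i$ vanishes unless $y\ll1$, and $\int\Psi_i(y,z)dz=0$. Moreover $\Psi_i$ and its derivatives under $y\partial_y$ and $\partial_z$ are $O(\log(2+1/y)(1+|z|)^{-10})$.

Let $f_i^\sharp$ be the sum (5.3) with the factor $\omega(Yy)$ inserted. Let $f_i^\flat$ be the sum with the factor $(1-\omega(Yy))\,\omega(|z|/Y)$ inserted. The fractions $a/c$ are $\gg1/N$ apart, so
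$$f_i=f_i^\flat+f_i^\sharp+O(Y^{-5}).$$
By (5.3), the mean of each of $|f_i^\flat|$ and $|f_i^\sharp|$ over $u\asymp U$ is $O(T^\e)$. Hence this error is acceptable.

The vectors $(yz,y)$ are the primitive vectors of the lattice $\mathbf a_N\mathbf n_u\mathbb Z^2$ in the upper half-plane. Thus $f_i^\flat(u)=\phi_i(\mathbf a_N\mathbf n_u)$, where $\phi_i$ is the sum over primitive vectors of a smooth function supported on vectors of length $\gg1/Y$ and $\ll Y$.

A unimodular lattice with such a primitive vector has shortest vector $\gg1/Y$. So $\phi_i\in C_c^\infty(\mathcal X)$ and $\mathcal S(\phi_1\otimes\overline{\phi_2})\ll Y^{O(1)}$. Siegel's mean value formula and $\int\Psi_i\,dz=0$ give $\int_{\mathcal X}\phi_i\ll Y^{-5}$. By Lemma 8 and partial integration, the pair $f_1^\flat,f_2^\flat$ contributes
$$\ll Y^{-10}+Y^{O(1)}Q^{-\kappa_0}\ll Y^{-1}$$
to (5.2), provided that $\kappa_2$ is small.

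We estimate the terms involving $f_1^\sharp$ or $f_2^\sharp$ by absolute values. Consider fractions $a_i/c_i$ in dyadic ranges $c_i\asymp C_i$. Then $C_1C_2\ll N/Y$, so $K:=UC_1C_2\ll T/Y$. One pair of fractions contributes
$$\ll T^\e\,\frac N{C_1C_2}\cdot\frac1{UN}=\frac{T^\e}K.$$
It is negligible unless $-a_i\asymp Uc_i$ and $|ra_1/c_1-a_2/c_2|\le T^\e/N$.

In that case $m=-a_1c_2$ and $m'=-a_2c_1$ satisfy $m,m'\asymp K$ and $|rm-m'|\ll T^\e K/T$. By Lemma 6 and the divisor bound, there are $O(T^\e K/Y)$ such pairs of fractions. Summing over $C_1$ and $C_2$ gives (5.2), and Proposition 3 is proved.

\vskip.3in
\noindent{\bf 6. The proofs of the theorems}

Proof of Theorem 2. We may assume $c\le\frac14$ and $\eta<\min(c/17,\kappa/4)$. It suffices to obtain $O(X^{3\eta})$ exceptional intervals. Write $\mathcal L=L_1L_2G$ and $T_0=X^{1/2+\eta}$. For $y>0$,
$$\frac1{2\pi i}\int_{(2)}y^se^{s^2/T_0^2}\frac{ds}s=1_{y\ge1}+O\bigl(\exp(-\tfrac14T_0^2\log^2y)\bigr).$$
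Since $b(n)\ll n^\e$, moving the line of integration gives, for $x\in[X,2X]$,
$$\Delta(x)=\frac1{2\pi i}\int_{(1/2)}\mathcal L(s)x^se^{s^2/T_0^2}\frac{ds}s+O(X^{\frac12-\eta+\e}).$$

Put $T_1=X^{c/4}$. Consider the same integral with $T_1$ in place of $T_0$, and move it to ${\rm Re}(s)=\frac12-c$. There $\mathcal L(s)\ll(1+|{\rm Im}\,s|)^2$, so this integral is $O(X^{1/2-c/2})$. We may therefore use the kernel
$$\mathcal K(s)=(e^{s^2/T_0^2}-e^{s^2/T_1^2})/s.$$
It is $O(|s|/T_1^2)$ for $|s|\le T_1$, so the range $|s|\ll T_1^{1/4}$ contributes $O(X^{1/2}/T_1)$.

Split the rest by a dyadic partition of unity, and treat negative $t$ by conjugation. For some $\delta_0>0$ we obtain
$$\Delta(x)\ll X^{\frac12}\sum_T|I_T(x)|+X^{\frac12-\delta_0},\qquad I_T(x)=\frac1T\int\mathcal L(\tfrac12+it)x^{it}V_T(t/T)dt. \eqno(6.1)$$
Here $T$ runs over the powers of 2 in $[X^{c/16},T_0\log X]$. The $V_T$ are weights, supported in $[\frac12,2]$ and independent of $x$.

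First let $T\le X^{1/2-\eta}$. Let $\delta_1\le\eta$ be an exponent for which Proposition 2 holds, and put $K=T^{\delta_1}$. By Mellin inversion and the hypothesis on $G$,
$$G(\tfrac12+it)=\sum_m\frac{g(m)}{m^{1/2+it}}\,\omega(m/K)+O(T^\e K^{-c}).$$
For $m\le2K$ we have $T^{2+2\eta}\le x/m\le T^{1/\eta}$. So Proposition 2 and (2.1) give
$$I_T(x)\ll T^\e(K^{\frac12}T^{-\delta_1}+K^{-c})\ll T^{\e-c\delta_1}$$
for every $x\in[X,2X]$. This saves a power of $X$.

Now let $T>X^{1/2-\eta}$ and $R=[X^\eta]\le T^\kappa$. Suppose that there are $R$ points $x_j\in[X,2X]$, at least $X/T$ apart, with
$$|I_T(x_j)|\ge X^{-\kappa\eta/4}. \eqno(6.2)$$
Choose $c_j$ of modulus one with $c_jI_T(x_j)=|I_T(x_j)|$.

We can write $L_1L_2=LL'$, where $L$ is as in Proposition 3 and $L'$ satisfies (2.1). If $L_1$ and $L_2$ both belong to $\mathbb Q(i)$, take $L=\zeta^2(s)$ and $L'=L^2(s,\chi_4)$. Cauchy's inequality then gives
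$$RX^{-\kappa\eta/4}\ll\frac{X^\e}T\int_{T/2}^{2T}|LL'(\tfrac12+it)|\,\Bigl|\sum_jc_jx_j^{it}\Bigr|dt\ll X^\e R^{1-\kappa/2}.$$
This is false for large $X$.

Hence the points satisfying (6.2) are covered by at most $X^\eta$ intervals of length $2X/T\le2X^{1/2+\eta}$. There are $O(\log X)$ values of $T$, so Theorem 2 follows from (6.1).

\medskip
Proof of Theorem 1. Take $L_1=L_2=\zeta^2(s)$. For $\Delta_4(x)$ take $G=1$.

For $E(x)$ take $G(s)=1/\zeta(2s)$, since $\sum d^2(n)n^{-s}=\zeta^4(s)/\zeta(2s)$. By [11], $\zeta(s)\ne0$ for ${\rm Re}(s)>\frac78$. Littlewood's argument (Section 14.2 of [15]) then gives $1/\zeta(s)\ll(1+|{\rm Im}\,s|)^\e$ for ${\rm Re}(s)\ge\frac9{10}$. So Theorem 2 applies with $c=\frac1{20}$.

\medskip
Proof of the Corollary. Apply Theorem 1 with $\eta/2$ in place of $\eta$. The exceptional set has measure $O(YX^{-\eta/2})$, and on it we use (1.1).

\vskip.3in
\noindent{\bf 7. Some remarks}

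Theorem 2 also applies to $\sum_{n\le x}r^2(n)$, where $r(n)$ counts representations as a sum of two squares, and to $\sum_{n\le x}d(n^3)$. By Section 6 of [7], their Dirichlet series are
$$\frac{16\,\zeta_{\mathbb Q(i)}^2(s)}{(1+2^{-s})\zeta(2s)}\qquad\hbox{and}\qquad\frac{\zeta^4(s)}{\zeta^3(2s)}\,G_1(s),$$
with $G_1(s)$ absolutely convergent for ${\rm Re}(s)>\frac13$. As for $E(x)$, the hypothesis on $G$ follows from [11]. Any zero-free half-plane ${\rm Re}(s)>\theta$ with $\theta<1$ would serve equally well.

The asymptotic formula for $d^2(n)$ in $(x,x+y]$ is given in [7] when $y/(x^{1/2}\log x)\to\infty$. Enlarge the exceptional intervals of Theorem 1 by $X^{1/2}$ on each side, and add one interval at $2X$. For all other $x\in[X,2X]$ we get
$$\sum_{x<n\le x+y}d^2(n)\sim\frac1{\pi^2}\,y(\log x)^3\qquad(X^{\frac12-\delta}\le y\le X^{\frac12}).$$

Theorem 1 also applies along sequences which are too sparse for (1.3). An interval of length $X^{1/2}$ in $[X,2X]$ contains at most one square. So for every $\eta>0$ there is $\delta>0$ such that $|\Delta_4(n^2)|+|E(n^2)|\le n^{1-\delta}$ for all but $O(N^\eta)$ integers $n\le N$.

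We have not computed $\delta$. It is very small, because the number of differencing steps grows like $1/\eta$. When $T\asymp x^{1/2}$, the operators $e^{i\sigma A/h}$ of Section 3 no longer correspond to small displacements, and the differencing cannot begin. This is why the exceptional intervals remain.

\vskip.3in
\noindent{\bf References}

{\small\parindent0pt\parskip3pt

[1] V. Blomer and Ph. Michel, The unipotent mixing conjecture, J. Anal. Math. 151 (2023), 25--57.

[2] E. Bombieri and H. Iwaniec, On the order of $\zeta(\frac12+it)$, Ann. Scuola Norm. Sup. Pisa (4) 13 (1986), 449--472.

[3] A. de Faveri and M. Pandey, The sixth moment of the Riemann zeta function, arXiv:2610.01035.

[4] A. Eskin, G. Margulis and S. Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori, Ann. of Math. 161 (2005), 679--725.

[5] G. H. Hardy and J. E. Littlewood, The approximate functional equation in the theory of the zeta-function, with applications to the divisor-problems of Dirichlet and Piltz, Proc. London Math. Soc. (2) 21 (1923), 39--74.

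[6] D. R. Heath-Brown, Mean values of the zeta-function and divisor problems, in: Recent Progress in Analytic Number Theory, Vol. 1, Academic Press, 1981, 115--119.

[7] C. Jia and A. Sankaranarayanan, The mean square of the divisor function, Acta Arith. 164 (2014), 181--208.

[8] M. Jutila, Lectures on a Method in the Theory of Exponential Sums, Tata Institute of Fundamental Research, 1987.

[9] E. Lindenstrauss, A. Mohammadi and Z. Wang, Effective equidistribution for some one parameter unipotent flows, arXiv:2211.11099.

[10] S. D. Miller and W. Schmid, Automorphic distributions, $L$-functions, and Voronoi summation for $GL(3)$, Ann. of Math. 164 (2006), 423--488.

[11] OpenAI, The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane ${\rm Re}\,s>7/8$, preprint, September 30, 2026, github.com/openai/math.

[12] K. Ramachandra and A. Sankaranarayanan, On an asymptotic formula of Srinivasa Ramanujan, Acta Arith. 109 (2003), 349--357.

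[13] S. Ramanujan, Some formulae in the analytic theory of numbers, Messenger of Math. 45 (1916), 81--84.

[14] H. Shimizu, On discontinuous groups operating on the product of the upper half planes, Ann. of Math. 77 (1963), 33--71.

[15] E. C. Titchmarsh, The Theory of the Riemann Zeta-Function, 2nd ed., revised by D. R. Heath-Brown, Oxford, 1986.

[16] A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, Ann. of Math. 172 (2010), 989--1094.

[17] B. M. Wilson, Proofs of some formulae enunciated by Ramanujan, Proc. London Math. Soc. (2) 21 (1923), 235--255.

[18] M. Zworski, Semiclassical Analysis, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

}
\end{document}
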